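\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\EE{\mathbb{E}}
\def\ii{{\rm i}}
\def\dd{{\rm d}}
\def\eps{\varepsilon}
\def\Os{\mathcal O_*}
\def\Tr{\mathop{\mathrm{Tr}}\nolimits}
\def\Re{\mathop{\mathrm{Re}}\nolimits}
\def\Im{\mathop{\mathrm{Im}}\nolimits}
\def\diag{\mathop{\mathrm{diag}}\nolimits}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{On microscopic and mesoscopic equilibrium for\\ power-law random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study real symmetric random matrices indexed by a cube in $\Z^d$, with Gaussian entries of size $|x-y|^{-\alpha}$. For $d=1$ these are the power-law random band matrices of Mirlin, Fyodorov, Dittes, Quezada and Seligman, who predicted an Anderson transition at $\alpha=1$. We prove that the eigenvalues have Wigner--Dyson statistics in the whole range $d/2<\alpha<d$, in every dimension, for every fixed bandwidth and every strength of the disorder. The density of states is H\"older continuous. At each energy where it is positive, the local correlations converge to those of the Gaussian Orthogonal Ensemble and the eigenvectors are completely delocalized. We also obtain a Central Limit Theorem for mesoscopic linear statistics. The model has no small parameter and its density of states is not explicit. The proof uses that every box contains a Dyson Brownian motion which, for $\alpha<d$, runs longer than its time to local equilibrium.
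\end{abstract}
\tableofcontents

\section{Introduction}

Dyson's Brownian motion \cite{Dyson} describes the eigenvalues of
\begin{equation}\label{eq:dbm}
H_0+\sqrt t\,W,
\end{equation}
where $H_0$ is a real symmetric $N\times N$ matrix and $W$ belongs to the Gaussian Orthogonal Ensemble (GOE), with $\EE W_{xy}^2=(1+\delta_{xy})/N$. Dyson predicted that the local statistics reach equilibrium once $Nt\gg1$. For the Hermitian version of \eqref{eq:dbm}, Duits and Johansson \cite{DJ} determined how the equilibrium then spreads over the mesoscopic scales. For independent initial points they followed the whole transition from the fluctuations of independent variables to those of random matrices. Microscopic equilibrium at a fixed energy was proved by Landon, Sosoe and Yau \cite{LSY}, and the mesoscopic theory was extended to general $\beta\ge1$ by Huang and Landon \cite{HL}. These results take as input that the spectrum of $H_0$ is regular down to the scale $t$.

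Much of the interest in the transition from independent levels to random matrix statistics comes from disordered systems. There the matrix has a spatial structure, and regularity of the spectrum on small scales is the main thing to be proved. In this paper we consider such a system. Let $H$ be indexed by a cube in $\Z^d$ with $N$ sites, and let its entries be independent centered Gaussian variables with
\begin{equation}\label{eq:prbm}
\EE H_{xy}^2\asymp(1+|x-y|)^{-2\alpha},\qquad \alpha>d/2 .
\end{equation}
We also allow a short-range part, such as an Anderson Hamiltonian of any strength. Anderson \cite{And} argued that strong disorder localizes if the hopping decays faster than $|x-y|^{-d}$, and Levitov \cite{Lev} that resonances destroy localization otherwise. For $d=1$, the ensemble \eqref{eq:prbm} was introduced by Mirlin, Fyodorov, Dittes, Quezada and Seligman \cite{MFDQS}. They predicted extended states with Wigner--Dyson statistics for $\alpha<1$, and localized states for $\alpha>1$. It has since become one of the standard models of the Anderson transition.

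The critical exponent can be read off from Dyson's time scale. In a box with $n$ sites all variances are at least of order $n^{-2\alpha/d}$. The restriction of $H$ to the box is therefore of the form \eqref{eq:dbm}, with
\begin{equation}\label{eq:theta}
t\asymp n^{-\theta},\qquad \theta=\frac{2\alpha}{d}-1,
\end{equation}
and $nt\gg1$ exactly when $\alpha<d$. This observation alone does not give the statistics of $H$, because the initial matrix $H_0$ is as complicated as $H$.

The closest rigorous results are the following. Fan, Yang and Yin \cite{FYY} treat the complex ensemble in $d=1$, with variances proportional to $(1+|x-y|/\mathsf b)^{-2\alpha}$. For $1/2<\alpha<1$ they prove an optimal local law, delocalization, quantum unique ergodicity and bulk universality, provided that the bandwidth $\mathsf b$ is at least a power of $N$. Their work builds on the recent progress for ordinary band matrices, see \cite{YY,ER}. A growing bandwidth makes each diagonal entry of the resolvent close to the Stieltjes transform of the semi-circle law. At fixed bandwidth these entries remain random. Von Soosten and Warzel \cite{vSW} study the ultrametric ensemble of \cite{FOR}, a hierarchical version of \eqref{eq:prbm} without a large parameter. They prove delocalization and GOE statistics in the range corresponding to $1/2<\alpha<3/4$, assuming a lower bound on the density of states. They leave open both this bound and the range $3/4\le\alpha<1$. The exponent $3/4$ corresponds to $t=N^{-1/2}$, where the usual concentration inequalities for the Stieltjes transform stop being useful.

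Our results cover all $d/2<\alpha<d$, with arbitrary constants in \eqref{eq:prbm}. We show in Theorem \ref{th:local} that the density of states is H\"older continuous and that a local law holds on all scales above $1/N$. At every energy of positive density we prove convergence to the GOE correlation functions (Theorem \ref{th:sine}), a mesoscopic Central Limit Theorem with the GOE variance (Theorem \ref{th:clt}) and complete delocalization of the eigenvectors (Theorem \ref{th:deloc}).

The main new step is Proposition \ref{prop:flat}. We do not try to approximate the resolvent $G(E+\ii\eta)$ by a deterministic matrix. We show instead that its diagonal changes on average by only $\mathcal O(\eta^c+(N\eta)^{-c})$ when $\eta$ is halved. For each $\eta$ this follows from one family of Dyson Brownian motions, placed in disjoint boxes whose size depends on $\eta$. No information is passed from one scale to the next, so the errors can simply be added.

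\section{Statement of results}

\subsection{Assumptions on the matrix}

Fix $d\ge1$ and $d/2<\alpha<d$, so that $0<\theta<1$ in \eqref{eq:theta}. We write $|x|$ for the maximum norm on $\Z^d$. Let $A$ and $X$ be independent real symmetric random matrices indexed by $\Z^d$, each with independent entries up to the symmetry. We assume the following.
\begin{enumerate}
\item The entries of $X$, including the diagonal ones, are centered Gaussian with $\EE X_{xy}^2=S(x-y)$, where for some $c_0,C_0>0$
\begin{equation}\label{eq:variance}
c_0(1+|x|)^{-2\alpha}\le S(x)\le C_0(1+|x|)^{-2\alpha}.
\end{equation}
\item The law of $A$ is translation invariant, its entries have moments of all orders, and $A_{xy}=0$ when $|x-y|$ exceeds a fixed constant.
\end{enumerate}
Let $\Lambda=\{1,\dots,L\}^d$ and $N=L^d$, and let $H$ be the restriction of $A+X$ to $\Lambda$. Its eigenvalues are $\lambda_1,\dots,\lambda_N$, with orthonormal eigenvectors $\psi_1,\dots,\psi_N$. We set
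\[
m_\Lambda(z)=\frac1N\Tr(H-z)^{-1},\qquad z\in\C_+=\{\Im z>0\}.
\]

For $A=0$ and $d=1$ this is the ensemble of \cite{MFDQS}, with any fixed bandwidth. Another example is $A=-\Delta+V$, with an i.i.d.\ potential $V$ that may be arbitrarily strong, while $c_0$ and $C_0$ may be arbitrarily small.

For a random variable $U$ we write $U=\Os(a)$ if $(\EE|U|^p)^{1/p}\le C_p\,a$ for every $p\ge1$, with $C_p$ independent of the volume and of the spectral parameters. Such bounds can be multiplied, and they are preserved by averages and conditional expectations. An event has \emph{overwhelming probability} if its complement has probability $\mathcal O(N^{-D})$ for every $D$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{The density of states}

\begin{theorem}\label{th:local}
There are a bounded, H\"older continuous probability density $\rho$ on $\R$ and an exponent $c=c(d,\alpha)>0$ such that, with $m(z)=\int\frac{\rho(x)\,\dd x}{x-z}$,
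\begin{equation}\label{eq:local}
m_\Lambda(E+\ii\eta)-m(E+\ii\eta)=\Os\big((N\eta)^{-c}\big),
\end{equation}
uniformly for $E\in\R$ and $1/N\le\eta\le1$. The function $m$ is bounded and H\"older continuous up to the real line.
\end{theorem}

In particular the \emph{bulk} $\{E:\rho(E)>0\}$ is an open set, and it carries the whole density of states.

\subsection{Eigenvalue statistics}

Let $\rho_k^{\rm GOE}$ be the limiting $k$-point correlation function in the bulk of the GOE, normalized so that $\rho_1^{\rm GOE}=1$. The following is our main result.

\begin{theorem}\label{th:sine}
Let $\rho(E)>0$, $k\ge1$ and $F\in C_c^\infty(\R^k)$. Then
\[
\lim_{L\to\infty}\EE\sum_{j_1,\dots,j_k\ {\rm distinct}}F\big(N\rho(E)(\lambda_{j_1}-E),\dots,N\rho(E)(\lambda_{j_k}-E)\big)=\int_{\R^k}F(x)\rho_k^{\rm GOE}(x)\,\dd x .
\]
\end{theorem}

There is no averaging over the energy, and the unfolding is deterministic. For the mesoscopic scales we consider the centered linear statistic
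\[
Y_N(f)=\sum_{j=1}^Nf\big(N^\gamma(\lambda_j-E)\big)-N^{1-\gamma}\rho(E)\int f(x)\,\dd x .
\]

\begin{theorem}\label{th:clt}
There is $c_*=c_*(d,\alpha)>0$ with the following property. Let $\rho(E)>0$, let $p\ge0$ be an integer, and let $f\in C_c^\infty(\R)$ be real with $\int x^jf(x)\,\dd x=0$ for $0\le j<p$. If
\begin{equation}\label{eq:range}
\theta<\gamma<1\qquad\text{and}\qquad 1-\gamma<c_*+p(\gamma-\theta),
\end{equation}
then $Y_N(f)$ converges in distribution to a centered Gaussian variable with variance
\[
\sigma(f)^2=\frac1{2\pi^2}\iint\left(\frac{f(u)-f(v)}{u-v}\right)^2\dd u\,\dd v .
\]
\end{theorem}

Thus every test function has GOE fluctuations on a polynomial range of scales. As the number of vanishing moments grows, this range approaches the scale $N^{-\theta}$ given by \eqref{eq:theta}. A dependence of this kind on vanishing moments was found in \cite{DJ} for independent initial points. It enters here for the same reason: the initial matrix contributes a random density, which is smooth below the scale $t$.

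\subsection{Eigenvectors}

\begin{theorem}\label{th:deloc}
Let $I\subset\R$ be a compact interval.
\begin{enumerate}
\item If $\rho>0$ on $I$, then for every $\eps>0$ we have, with overwhelming probability,
\[
\max_{j:\,\lambda_j\in I}\ \max_{x\in\Lambda}\ |\psi_j(x)|^2\le N^{-1+\eps}.
\]
\item There are $c,C>0$ such that for all $L$ and all $M\ge1$,
\[
\EE\,\frac1N\sum_{j:\,\lambda_j\in I}\ \sum_{x:\,|\psi_j(x)|^2>M/N}|\psi_j(x)|^2\le CM^{-c}.
\]
\end{enumerate}
\end{theorem}

The second statement has no loss in $N$. It implies that a typical eigenvector occupies a positive fraction of the sites.

\subsection{Two estimates for the resolvent}

The theorems are derived from two estimates in which the matrix $A$ plays no role. The first is a Wegner estimate with exponential tails. It is a variant of \cite[Theorem 2.2]{vSW} that also controls the real part without a logarithmic loss. We identify functions of the sites with diagonal matrices.

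\begin{proposition}\label{prop:wegner}
Let $H=H'+V$, where $H'$ is a finite real symmetric random matrix and the $V_x$ are independent Gaussian variables with variances at least $\sigma^2>0$, independent of $H'$. Let $Z$ be a deterministic diagonal matrix with $\Im Z>0$. Let $\eta>0$, and let $0\le w_x\le1$ be weights that vanish unless $\Im Z_x\ge\eta$. Then $T=\sum_xw_x(H-Z)^{-1}_{xx}$ satisfies
\begin{equation}\label{eq:wegner}
\EE\exp\big(\eta\Re(\omega T)\big)\le\exp\Big(C\eta\sum_xw_x\Big),\qquad|\omega|=1,
\end{equation}
where $C$ depends only on $\sigma$. In particular $T=\Os(\sum_xw_x+1/\eta)$.
\end{proposition}

A \emph{box of scale} $\ell\in\mathbb N$ is a product of $d$ integer intervals, each having at least $\ell$ and fewer than $2\ell$ points. It can be partitioned into boxes of any smaller scale. We write $P_B$ for the coordinate projection on a set $B$.

\begin{proposition}\label{prop:flat}
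Let $H=A+X$ on $\Lambda$, where $A$ is any deterministic real symmetric matrix and $X$ is symmetric with independent centered Gaussian entries satisfying $\EE X_{xy}^2\ge c_0(1+|x-y|)^{-2\alpha}$. Let $B\subset\Lambda$ be a box, let $z_0\in\C_+$, and set
\[
G(z)=\big(H-zP_B-z_0P_{\Lambda\setminus B}\big)^{-1}.
\]
There is $c=c(d,\alpha)>0$ such that, for $\eta=\Im z\in[1/|B|,1]$,
\begin{equation}\label{eq:flat}
\frac1{|B|}\sum_{x\in B}\eta\,|G_{xx}'(z)|=\Os\big(\eta^c+(|B|\eta)^{-c}\big).
\end{equation}
The constants $C_p$ depend only on $p,d,\alpha$ and $c_0$.
\end{proposition}

Since $\eta|G'_{xx}|\le\Im G_{xx}$, the left-hand side is $\Os(1)$ by Proposition \ref{prop:wegner}. The content of \eqref{eq:flat} is a gain that is integrable against $\dd\eta/\eta$. By conditioning, the proposition also applies to a random $A$ independent of $X$.

\subsection{Further remarks}

\begin{remark}
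The condition $\alpha<d$ is the predicted boundary for statements that hold at every disorder. For deterministic hopping with $\alpha>d$, localization at strong disorder is a theorem of Aizenman and Molchanov \cite{AM}. We make no claim about $\alpha\ge d$. For $\alpha\le d/2$ the variances are not summable, and the matrix requires an $N$-dependent normalization.
\end{remark}

\begin{remark}
The exponents $c$ and $c_*$ that we obtain are small, and we do not expect \eqref{eq:local} or \eqref{eq:range} to be optimal. The Gaussian law of $X$ is used in an essential way. Universality with respect to the law of the long-range entries is not addressed here.
\end{remark}

\subsection{Overview of the rest of the paper}

In Section \ref{sec:local} we deduce Theorem \ref{th:local} from the two propositions, and in Section \ref{sec:stat} we prove Theorems \ref{th:sine} and \ref{th:clt}. The propositions are proved in Sections \ref{sec:wegner} and \ref{sec:flat}, which use nothing from the preceding sections except Lemma \ref{lem:split}. Section \ref{sec:deloc} refines the argument of Section \ref{sec:flat} to a pointwise estimate and proves Theorem \ref{th:deloc}.

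\section{Proof of Theorem \ref{th:local}}\label{sec:local}

\subsection{Preliminaries}

We first make \eqref{eq:theta} precise. Set $c_1=2^{-2\alpha-2}c_0$.

\begin{lemma}\label{lem:split}
Let $X$ be as in Proposition \ref{prop:flat}. Consider disjoint boxes $b\subset\Lambda$ of scale $\ell$, put $n=\ell^d$, and let $0<t\le c_1n^{-\theta}$. Then we can realize $X=X_0+W$ with independent centered Gaussian matrices $X_0$ and $W$, each with independent entries up to the symmetry, such that $\EE(X_0)_{xy}^2\ge\frac12\EE X_{xy}^2$ and
\[
\EE W_{xy}^2=\frac{t(1+\delta_{xy})}{|b|}\ \text{ if $x,y$ lie in the same box $b$},\qquad W_{xy}=0\ \text{ otherwise}.
\]
\end{lemma}
\begin{proof}
For $x,y\in b$ we have $\EE X_{xy}^2\ge c_0(2\ell)^{-2\alpha}=4c_1n^{-1-\theta}\ge4t/|b|$.
\end{proof}

For a box $B\subset\Z^d$, let $H_B$ be the restriction of $A+X$ to $B$ and $m_B(z)=|B|^{-1}\Tr(H_B-z)^{-1}$. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm.

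\begin{lemma}\label{lem:global}
The limit $m(z)=\lim_{L\to\infty}\EE m_\Lambda(z)$ exists and is the Stieltjes transform of a probability measure. There is $c_2=c_2(d,\alpha)\in(0,\theta/2]$ such that for every box $B$ and $\eta=\Im z\le1$,
\begin{equation}\label{eq:global}
m_B(z)-m(z)=\Os\big(\eta^{-2}|B|^{-c_2}\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $B$ have scale $\ell$. Cover all but $o(N)$ sites of $\Lambda$ by disjoint translates of $B$. Obtain $H^\circ$ from $H$ by deleting all entries that join one of these translates to its complement. Treating separately the sites within distance $\sqrt\ell$ of the complement of $B$, we find
\[
\frac1N\EE\|H-H^\circ\|_2^2\le\frac2{|B|}\sum_{x\in B,\,y\notin B}\EE(A+X)_{xy}^2\le C\big(\ell^{-1/2}+\ell^{-(2\alpha-d)/2}\big).
\]
By the resolvent identity, the normalized traces of the two resolvents differ by at most $\eta^{-2}N^{-1/2}\|H-H^\circ\|_2$. Hence
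\[
\limsup_{L\to\infty}|\EE m_\Lambda(z)-\EE m_B(z)|\le C\eta^{-2}|B|^{-c}.
\]
This shows that the limit exists and bounds $\EE m_B-m$. No mass is lost, since $N^{-1}\EE\Tr H^2$ is bounded.

Order the sites and group the entries into the independent families $(H_{xy})_{y\le x}$. Changing one family is a perturbation of rank at most two, and it changes $m_B$ by at most $4/(|B|\eta)$. McDiarmid's inequality gives $m_B-\EE m_B=\Os(\eta^{-1}|B|^{-1/2})$.
\end{proof}

\subsection{The local law along the flow}

Until the end of Section \ref{sec:stat} we fix
\[
t=c_1N^{-\theta}.
\]
By Lemma \ref{lem:split}, applied to the single box $\Lambda$, we can write $H=H_t$, where $H_s=H_0+\mathcal B_s$ for $0\le s\le t$. Here $\mathcal B$ is a symmetric matrix Brownian motion independent of $H_0$, with $\EE(\mathcal B_s)_{xy}^2=s(1+\delta_{xy})/N$. Let $m_s(z)=N^{-1}\Tr(H_s-z)^{-1}$. We prove the slightly stronger statement that, uniformly for $0\le s\le t$,
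\begin{equation}\label{eq:flowlaw}
m_s(E+\ii\eta)-m(E+\ii\eta)=\Os\big((N\eta)^{-c}\big),\qquad 1/N\le\eta\le1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:local} and of \eqref{eq:flowlaw}]
Apply Propositions \ref{prop:wegner} and \ref{prop:flat} to the whole of $\Lambda$, take expectations, and let $L\to\infty$. We obtain $|m(z)|\le C$ and $|m'(z)|\le C(\Im z)^{c-1}$ for $\Im z\le1$. Hence $m$ is H\"older continuous up to $\R$, and it is the Stieltjes transform of the density $\rho=\pi^{-1}\Im m$.

Proposition \ref{prop:flat} applies to $H_s$, with $c_0/2$ in place of $c_0$. Let $\eta_1=\max(\eta,N^{-c_2/4})$. Integration of \eqref{eq:flat} gives
\[
m_s(E+\ii\eta)-m_s(E+\ii\eta_1)=\Os\big(N^{-c}+(N\eta)^{-c}\big),
\]
and the corresponding difference for $m$ is $\mathcal O(N^{-c})$. At the point $E+\ii\eta_1$ we have
\[
|m_s-m_t|\le\eta_1^{-2}N^{-1/2}\|\mathcal B_t-\mathcal B_s\|_2=\Os(N^{-c_2/2}),
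\]
and $m_t-m=\Os(N^{-c_2/2})$ by \eqref{eq:global}. This proves \eqref{eq:flowlaw}.
\end{proof}

The exponent in \eqref{eq:flowlaw} does not depend on the order of the moment. We can therefore apply Markov's inequality on a grid of polynomially many points $(s,z)$, and use the Lipschitz bound for the resolvent and the modulus of continuity of $\mathcal B$ in between. For fixed $E$ and $\eps>0$ this gives, with overwhelming probability,
\begin{equation}\label{eq:uniform}
|m_s(z)-m(z)|\le N^{-c\eps}\qquad\text{for }0\le s\le t,\quad|\Re z-E|\le1,\quad N^{-1+\eps}\le\Im z\le1 .
\end{equation}

\section{Proofs of Theorems \ref{th:sine} and \ref{th:clt}}\label{sec:stat}

\subsection{The free convolution}

Fix $E$ with $\rho(E)>0$ and put $\eta_*=N^{-(1+\theta)/2}$. Let $\Omega_0$ be the event that $\|H_0\|\le N^2$ and that \eqref{eq:uniform} holds for $s=0$ and $\eps=(1-\theta)/2$, that is, down to $\Im z=\eta_*$. It depends only on $H_0$ and has overwhelming probability. For $z\in\C_+$ let $\widehat m(z)$ be the unique solution in $\C_+$ of
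\begin{equation}\label{eq:fc}
\widehat m(z)=m_0\big(z+t\widehat m(z)\big).
\end{equation}
It is the Stieltjes transform of a probability density $\widehat\rho$, see \cite{Biane}.

\begin{lemma}\label{lem:fc}
Let $a=\pi\rho(E)/4$. There is $c_*=c_*(d,\alpha)>0$ such that, on $\Omega_0$ and for large $N$, the function $\widehat m$ continues analytically to the disc $|z-E|<at$ and satisfies $|\widehat m(z)-m(E)|\le N^{-c_*}$ there.
\end{lemma}
\begin{proof}
Let $z$ be in this disc and $|w-m(E)|\le a$. Then $\Im(z+tw)\ge2at\ge\eta_*$ and $|z+tw-E|\le Ct$. By the definition of $\Omega_0$ and the H\"older continuity of $m$ we have $|m_0(z+tw)-m(E)|\le N^{-c_*}$. By Rouch\'e's Theorem, $w-m_0(z+tw)$ has exactly one zero in $|w-m(E)|<a$. This zero is analytic in $z$, lies within $N^{-c_*}$ of $m(E)$, and equals $\widehat m(z)$ for $z\in\C_+$.
\end{proof}

\subsection{Proof of Theorem \ref{th:sine}}

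We use the fixed energy universality theorem of Landon, Sosoe and Yau, in the following form.

\begin{theorem}[{\cite[Theorem 2.2]{LSY}}]\label{th:LSY}
Let $\delta,c,C>0$ be fixed, and suppose that
\[
N^{-1+\delta}\le\eta_*\le N^{-\delta},\qquad r_*\le N^{-\delta},\qquad N^\delta\eta_*\le t\le N^{-\delta}r_*^2 .
\]
Let $V=V_N$ be deterministic real diagonal matrices with $\|V\|\le N^C$ and
\[
c\le\Im\frac1N\Tr(V-z)^{-1}\le C\qquad\text{for }|\Re z|\le r_*,\quad\eta_*\le\Im z\le10 .
\]
Multiply the eigenvalues of $V+\sqrt t\,W$, with $W$ a GOE matrix, by $N\widehat\rho_V(0)$, where $\widehat\rho_V$ is the free convolution density defined from $V$ as in \eqref{eq:fc}. Then their correlation functions, tested against functions in $C_c^\infty(\R^k)$, converge to $\rho_k^{\rm GOE}$.
\end{theorem}

As the sequence $V_N$ is arbitrary, the convergence is uniform over all $V$ satisfying the hypotheses.

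\begin{proof}[Proof of Theorem \ref{th:sine}]
Condition on $H_0$ and assume $\Omega_0$. By the orthogonal invariance of $\mathcal B_t$ we may take $V=H_0-E$ to be diagonal. Let $r_*=N^{-\theta/4}$ and $\delta=\min(\theta,1-\theta)/4$. The bounds on the Stieltjes transform hold for $\Im z\le1$ because $m$ is continuous and $\Im m>0$ on the segment $E+\ii[0,1]$. They extend to $\Im z\le10$ by Harnack's inequality. So Theorem \ref{th:LSY} gives the conclusion for the conditional expectation, uniformly on $\Omega_0$, but with $\widehat\rho(E)$ in place of $\rho(E)$.

By Lemma \ref{lem:fc} we have $|\widehat\rho(E)-\rho(E)|\le N^{-c_*}$. Replacing one by the other changes the sum by at most $CN^{-c_*}\mathcal N^k$, where $\mathcal N$ is the number of eigenvalues within $C/N$ of $E$. By Proposition \ref{prop:wegner}, $\mathcal N\le C\Im m_\Lambda(E+\ii/N)=\Os(1)$. Finally, the complement of $\Omega_0$ contributes at most $CN^k\,\mathbb P(\Omega_0^c)=o(1)$.
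\end{proof}

\subsection{Proof of Theorem \ref{th:clt}}

\begin{proof}
We follow the Stieltjes transform along characteristics, as in \cite{HL}. We work on $\Omega_0$. Let $\eta=N^{-\gamma}$, so that $\eta\ll t$. By Lemma \ref{lem:fc} and Cauchy's estimates, the $p$-th derivative of $\widehat\rho-\rho(E)$ is $\mathcal O(N^{-c_*}t^{-p})$ within distance $at/2$ of $E$. Taylor's formula and the vanishing moments give
\[
N\eta\int f(x)\big(\widehat\rho(E+\eta x)-\rho(E)\big)\dd x=\mathcal O\big(N^{1-\gamma-c_*-p(\gamma-\theta)}\big)=o(1).
\]
So we may center by $\widehat\rho$. In the rest of the proof, $\widehat m$ denotes the Stieltjes transform of $\widehat\rho$ in both half-planes.

Let $\widetilde f$ be a compactly supported almost analytic extension of $f$, symmetric under conjugation, with $\bar\partial\widetilde f(w)=\mathcal O(|\Im w|^k)$ for every $k$. Put $\eps=(1-\gamma)/3$. The Helffer--Sj\"ostrand formula gives
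\begin{equation}\label{eq:HS}
Y_N(f)=\frac{N\eta}\pi\int_{|\Im w|\ge N^{-\eps}}\bar\partial\widetilde f(w)\,(m_t-\widehat m)(E+\eta w)\,\dd^2w+o(1).
\end{equation}
The omitted strip is negligible because $N\eta|m_t-\widehat m|\le2N/|\Im w|$.

Let $z=E+\eta w$ with $w$ in the domain of integration, and set
\[
y=|\Im z|,\qquad z_s=z+(t-s)\widehat m(z),\qquad\Delta_s=m_s(z_s)-\widehat m(z).
\]
Then $\Delta_0=0$ by \eqref{eq:fc}, and $|\Im z_s|\asymp y+t-s$. It\^o's formula reads
\[
\dd\Delta_s=\Delta_s\,m_s'(z_s)\,\dd s+\frac{m_s''(z_s)}{2N}\,\dd s+\dd\mathcal M_s(z),\qquad
\dd\mathcal M_s(z)=-\frac1N\Tr\big((H_s-z_s)^{-2}\dd\mathcal B_s\big).
\]
On the event \eqref{eq:uniform} we have $m_s(\zeta)=m(E)+\mathcal O(N^{-c})$ for $|\zeta-E|\le Ct$ and $\Im\zeta\ge N^{-1+\eps}$, where $c$ now depends on $\gamma$. By Cauchy's estimates, $m_s^{(k)}(\zeta)=\mathcal O(N^{-c}|\Im\zeta|^{-k})$ for $k=1,2,3$ and $|\Im\zeta|\ge N^{-1+2\eps}$. Therefore
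\[
\int_0^t|m_s'(z_s)|\,\dd s\le CN^{-c}\log N,\qquad\int_0^t\frac{|m_s''(z_s)|}N\,\dd s\le\frac{CN^{-c}}{Ny},
\]
and the quadratic variation of $\mathcal M(z)$ is at most $CN^{-2}\int_0^t|\Im z_s|^{-3}\dd s\le C(Ny)^{-2}$. The exponential martingale inequality gives $\sup_s|\mathcal M_s|\le N^{c/4}/(Ny)$ with overwhelming probability. Gr\"onwall's inequality then yields
\[
|\Delta_t-\mathcal M_t(z)|\le N^{-c/2}/(Ny).
\]
Both terms on the left have polynomially bounded second moments, so this bound also holds in expectation, up to a constant. Hence we may replace $m_t-\widehat m$ by $\mathcal M_t$ in \eqref{eq:HS}. The result is the terminal value of a real continuous martingale starting from zero. It suffices to show that its bracket converges in probability to $\sigma(f)^2$.

For two points $z,z'$ as above, let $y$ now be the smaller of $|\Im z|$ and $|\Im z'|$. We have
\[
N^2[\mathcal M(z),\mathcal M(z')]_t=2\int_0^t\partial_\zeta\partial_{\zeta'}\frac{m_s(\zeta)-m_s(\zeta')}{\zeta-\zeta'}\bigg|_{\zeta=z_s,\,\zeta'=z_s'}\dd s .
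\]
If $z,z'$ lie in the same half-plane, the bound on $m_s'''$ shows that the integrand is $\mathcal O(N^{-c}(y+t-s)^{-3})$. If they lie in opposite half-planes, then up to the same error it equals
\[
-2\,\frac{\widehat m(z)-\widehat m(z')}{(z_s-z_s')^3}=-\frac{\dd}{\dd s}\frac1{(z_s-z_s')^2}.
\]
Since $|z_0-z_0'|\ge ct\gg\eta$ in the latter case, the bracket converges to
\[
-\frac4{\pi^2}\int_{\C_+}\int_{\C_-}\frac{\bar\partial\widetilde f(w)\,\bar\partial\widetilde f(w')}{(w-w')^2}\,\dd^2w'\,\dd^2w
=\frac1{\pi^2}\int_0^\infty\xi\,\Big|\int f(x){\rm e}^{\ii\xi x}\dd x\Big|^2\dd\xi=\sigma(f)^2 .
\]
Here we used $-(w-w')^{-2}=\int_0^\infty\xi{\rm e}^{\ii\xi(w-w')}\dd\xi$, Stokes' Theorem and Plancherel's formula.
\end{proof}

\section{Proof of Proposition \ref{prop:wegner}}\label{sec:wegner}

\subsection{Preliminaries}

Let $H$ be real symmetric, let $Z$ be diagonal with $\Gamma=\Im Z>0$, and let $G=(H-Z)^{-1}$. Then $G$ is symmetric and $\Im G=G\Gamma G^*$. Moreover $\Gamma^{1/2}G\Gamma^{1/2}=(h-\ii)^{-1}$ with a real symmetric matrix $h$, so its norm is at most one. If $\Gamma\ge\eta$ on a set $B$, it follows that
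\begin{equation}\label{eq:ward}
\eta\sum_{y\in B}|G_{xy}|^2\le\sum_y\Gamma_y|G_{xy}|^2=\Im G_{xx},\qquad\|P_BGP_B\|\le\frac1\eta .
\end{equation}
Suppose that $\widetilde Z$ agrees with $Z$ outside $B$ and that also $\Im\widetilde Z\ge\eta$ on $B$. Differentiating $\log\Im G_{xx}$ along the segment from $Z$ to $\widetilde Z$ and using \eqref{eq:ward}, we get
\begin{equation}\label{eq:harnack}
\Im(H-\widetilde Z)^{-1}_{xx}\le\exp\big(\|Z-\widetilde Z\|/\eta\big)\,\Im(H-Z)^{-1}_{xx}.
\end{equation}

\subsection{The exponential moment}

\begin{proof}[Proof of Proposition \ref{prop:wegner}]
Let $G=(H-Z)^{-1}$ and let $\EE_x$ be the expectation over $V_x$. By the Schur complement formula $G_{xx}=(V_x-\zeta)^{-1}$, where $\zeta\in\C_+$ does not depend on $V_x$. Writing this as $\ii\int_0^\infty{\rm e}^{-\ii u(V_x-\zeta)}\dd u$, we find
\begin{equation}\label{eq:average}
\EE_x\Im G_{xx}\le|\EE_xG_{xx}|\le\int_0^\infty{\rm e}^{-\sigma^2u^2/2}\dd u=C.
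\end{equation}
Let $T^{(x)}$ be defined as $T$, but with the site $x$ removed. It does not depend on $V_x$, and by \eqref{eq:ward}
\[
|T-T^{(x)}|=\frac{|\sum_yw_yG_{xy}^2|}{|G_{xx}|}\le\frac{\Im G_{xx}}{\eta|G_{xx}|}\le\frac1\eta .
\]
For $0\le s\le\eta$ put $U=\exp(s\Re\omega T)$ and $U^{(x)}=\exp(s\Re\omega T^{(x)})$. Then $U^{(x)}\le{\rm e}\,U$ and $|U-U^{(x)}|\,|G_{xx}|\le{\rm e}\,U^{(x)}\Im G_{xx}$. By \eqref{eq:average},
\[
\frac{\dd}{\dd s}\EE U=\sum_xw_x\EE\big[U\Re(\omega G_{xx})\big]\le C\sum_xw_x\,\EE U^{(x)}\le C\sum_xw_x\,\EE U .
\]
Integration from $0$ to $\eta$ gives \eqref{eq:wegner}. The moment bound follows by taking $\omega=\pm1,\pm\ii$.
\end{proof}

\subsection{A uniform version}

We will need the estimate for a spectral parameter that depends on $H$. For a function $f$ on a set $B$ we write $\av f=|B|^{-1}\sum_{x\in B}f_x$.

\begin{lemma}\label{lem:uniformwegner}
Let $H$ be as in Proposition \ref{prop:wegner}. Let $B$ be partitioned into blocks with at least $n$ sites each, and let $\Im z=\eta\ge1/n$. Consider all diagonal $Z$ that are constant on each block, satisfy $\Im Z\ge\eta$ on $B$, and take a prescribed value in $\C_+$ outside $B$. There is a random variable $\xi=\Os(1)$ such that, simultaneously for all these $Z$,
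\[
\av{\Im\diag(H-Z)^{-1}}\le\xi+\frac C{n\eta}\av{\log\big(2+|Z-z|/\eta\big)} .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:harnack} it suffices to consider $Z$ whose value $Z_b$ on each block $b$ lies in $z+\eta(\Z+\ii\Z_{\ge0})$. Summing over these $Z$, set
\[
\Xi=\sum_Z\exp\Big(\eta|B|\av{\Im\diag(H-Z)^{-1}}\Big)\prod_b\big(2+|Z_b-z|/\eta\big)^{-3}.
\]
There are at most $|B|/n\le\eta|B|$ blocks, so \eqref{eq:wegner} gives $\EE\,\Xi\le{\rm e}^{C\eta|B|}$. Hence $(\log\Xi)_+/(\eta|B|)=\Os(1)$. Each term of the sum is at most $\Xi$, and the statement follows by taking logarithms.
\end{proof}

\section{Proof of Proposition \ref{prop:flat}}\label{sec:flat}

\subsection{Overview of the proof}

Fix $z$ and $\eta=\Im z$, and let $\ell_B$ be a scale of $B$. We choose
\begin{equation}\label{eq:par1}
\nu=\frac{1+\theta}{2\theta}>1,\qquad\ell=\min\big(\ell_B,\lfloor\eta^{-\nu/d}\rfloor\big),\qquad n=\ell^d,
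\end{equation}
and
\begin{equation}\label{eq:par2}
\kappa=\min\big((n\eta)^{1/3},\eta^{-(1-\theta)/4}\big),\qquad t=\kappa\eta .
\end{equation}
We will prove that the left-hand side of \eqref{eq:flat} is $\Os(\kappa^{-1/12})$. This implies the proposition, because $n\eta\ge c\min(|B|\eta,\eta^{1-\nu})$. In view of the trivial bound $\Os(1)$, we may assume that $\kappa$ is larger than any given constant. Then
\[
tn^\theta\le\eta^{(1-\theta)/4}\le1/\kappa\le c_1 .
\]
The assumption $\alpha<d$ is used only here. It allows us to have $1/n\ll\eta\ll t\le c_1n^{-\theta}$.

Partition $B$ into boxes $b$ of scale $\ell$, which we call blocks. By Lemma \ref{lem:split} we have $H=H_0+W$, where $W$ is a direct sum of GOE matrices on the blocks. Proposition \ref{prop:wegner} applies to both $H$ and $H_0$. Let $\EE_W$ be the expectation over $W$. For a function $f$ on $B$, let $\Pi f$ be the function obtained by averaging $f$ over each block. On $B$ we define
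\[
g=\Pi\diag G,\qquad\mu=\EE_Wg,\qquad Z=z+t\mu,
\]
and we put $Z=z_0$ outside $B$. Finally, let
\[
R=(H_0-Z)^{-1},\qquad r=\Pi\diag R,\qquad e_x=\EE_WG_{xx}-R_{xx}.
\]
With $t$ and the blocks kept fixed, all these quantities are analytic functions of $z\in\C_+$. By Proposition \ref{prop:wegner}, $g_x$ and $\mu_x$ are $\Os(1)$.

We first show that $e$ is small, so that $Z$ approximately solves the equation $Z=z+t\,\Pi\diag(H_0-Z)^{-1}$. We then differentiate this equation and show that $\eta Z'$ is typically much smaller than $\Im Z$. We use neither a lower bound on $\Im\mu$ nor any comparison between different blocks.

\subsection{The loop equations}

\begin{lemma}\label{lem:loop}
We have
\begin{align}
\av{\big(\Pi(|e|+\eta|e'|)\big)^2}^{1/2}&=\Os(\kappa^{-3/2}),\label{eq:error}\\
\av{\eta\,|\diag(G'-\EE_WG')|}&=\Os(\kappa^{-1}).\label{eq:fluct}
\end{align}
\end{lemma}
\begin{proof}
We prove the bounds for $e$ and for $G-\EE_WG$. The proof applies, with other constants, at every point of the circle of radius $\eta/2$ around $z$. The bounds for the derivatives then follow from Cauchy's formula.

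\emph{Step 1: fluctuations.} We use the inequality of Maurey and Pisier \cite{Pis}: a Lipschitz function $F$ of a standard Gaussian vector satisfies $\EE|F-\EE F|^p\le C_p\EE|\nabla F|^p$ for $p\ge1$. The matrix $W$ is a linear function of such a vector, with Lipschitz constant at most $(2t/n)^{1/2}$ in the Hilbert--Schmidt norm. For $x\in b$ we obtain from \eqref{eq:ward} and $n\eta\ge\kappa^3$ that
\begin{align}
|\nabla g_x|&\le\Big(\frac{2t}n\Big)^{1/2}\frac{\|P_BGP_bGP_B\|_2}{|b|}\le\frac{(2\kappa\Im g_x)^{1/2}}{n\eta},\label{eq:grad1}\\
|\nabla G_{xx}|&\le\Big(\frac{2t}n\Big)^{1/2}\frac{\Im G_{xx}}\eta\le\frac{\sqrt2}\kappa\Im G_{xx}.\label{eq:grad2}
\end{align}
Let $\Phi=\av{|\diag(G-\EE_WG)|}$. By \eqref{eq:grad2} and the case $p=1$ we have $\EE_W\Phi\le C\av{\Im\mu}/\kappa$. Also $|\nabla\Phi|\le C\av{\Im g}/\kappa$. Hence $\Phi=\Os(1/\kappa)$, which gives \eqref{eq:fluct}. From \eqref{eq:grad1} we get
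\begin{equation}\label{eq:delta}
\delta_x:=\kappa\Big(|g_x-\mu_x|+\frac1{n\eta}\Big)=\Os(\kappa^{-3/2}).
\end{equation}

\emph{Step 2: the equation.} For $x\in b$, Gaussian integration by parts gives
\[
\EE_W(WG)_{xy}=-\frac t{|b|}\sum_{v\in b}\EE_W\big[G_{vv}G_{xy}+G_{xv}G_{vy}\big].
\]
Inserting this in the definition of $G$, we obtain
\begin{equation}\label{eq:loop}
\EE_WG=R+R\,\EE_W[DG],\qquad D=t(g-\mu)P_B+\sum_b\frac t{|b|}P_bGP_b .
\end{equation}
This is a block version of the loop equation in \cite[Lemma 4.1]{DJ}. The matrix $D$ is block diagonal, and on the block containing $y$ its norm is at most $\eta\delta_y$.

For $x,y\in B$ put $k_{xy}=\eta|G_{xy}|^2$. This matrix is symmetric and $\sum_yk_{xy}\le\Im G_{xx}$. By the Cauchy--Schwarz inequality and \eqref{eq:ward},
\begin{equation}\label{eq:ex}
|e_x|^2\le\Im R_{xx}\ \EE_W\sum_{y\in B}k_{xy}\delta_y^2 .
\end{equation}
Let $\chi^2=\EE_W\Pi(k\delta^2)$, where $k\delta^2$ is the matrix $k$ applied to the function $\delta^2$. Averaging over a block gives $\Pi|e|\le(\Im r)^{1/2}\chi$. Since $\Im r\le\Im\mu+\Pi|e|$, it follows that
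\[
\Pi|e|\le(\Im\mu)^{1/2}\chi+\chi^2 .
\]
Two applications of the Cauchy--Schwarz inequality with the weights $k_{xy}$ give
\[
\av{\big(\Pi(k\delta^2)\big)^2}\le\frac1{|B|}\sum_{x,y\in B}k_{xy}\,\Im g_x\,\delta_y^4\le\av{(\Im g)^3}^{1/2}\av{\delta^8\Im g}^{1/2}.
\]
By \eqref{eq:delta} we conclude that $\av{\chi^4}=\Os(\kappa^{-6})$, and \eqref{eq:error} follows.
\end{proof}

\subsection{A trace inequality}

The cancellation that distinguishes $G^2$ from $GG^*$ comes from the following lemma. The symmetrized form in which we use it is familiar from the stability theory of the matrix Dyson equation \cite{AEK}.

\begin{lemma}\label{lem:trace}
Let $h$ be Hermitian, $Q=(h-\ii)^{-1}$ and $J=\Im Q=QQ^*=(1+h^2)^{-1}$. For every complex diagonal matrix $u$,
\begin{equation}\label{eq:trace}
\Re\Tr(\bar uQuQ)\le\Tr(|u|^2J)-\Tr(|u|^2J^2).
\end{equation}
Moreover, for $M\ge1$,
\begin{equation}\label{eq:JM}
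J\le2M^2J^2+\frac2M\Im(h-\ii M)^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
We have
\[
\|\bar uQ-Q^*\bar u\|_2^2=2\Tr(|u|^2J)-2\Re\Tr(\bar uQuQ).
\]
In an eigenbasis of $h$, where $Q$ has eigenvalues $q_i\in\C_+$, the matrix on the left has entries $(\bar u)_{ij}(q_j-\bar q_i)$. Since $|q_j-\bar q_i|^2\ge(\Im q_i)^2+(\Im q_j)^2$ and $u$ is normal, the left-hand side is at least $2\Tr(|u|^2J^2)$. This proves \eqref{eq:trace}. Inequality \eqref{eq:JM} is the scalar inequality
\[
\frac1{1+h^2}\le\frac{2M^2}{(1+h^2)^2}+\frac2{M^2+h^2},
\]
in which the first term suffices for $|h|\le M$ and the second for $|h|\ge M$.
\end{proof}

\subsection{Estimating the derivative}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Set
\[
\Gamma=\Im Z,\qquad h=\Gamma^{-1/2}(H_0-\Re Z)\Gamma^{-1/2},\qquad u=\eta Z'/\Gamma,
\]
so that $Q=(h-\ii)^{-1}=\Gamma^{1/2}R\Gamma^{1/2}$. The function $u$ is constant on blocks and vanishes outside $B$. Each $Z_x$ maps $\C_+$ into itself, so $|u|\le1$ by the Schwarz--Pick lemma. On $B$ we write
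\[
\varrho=\Gamma/t=\kappa^{-1}+\Im\mu .
\]
Then $\varrho_x=\Os(1)$, $J_{xx}=t\varrho_x\Im R_{xx}$ and $\Im r\le\varrho+\Pi|e|$.

\emph{Step 1.} Differentiate $Z=z+t(r+\Pi e)$, use $R'=RZ'R$, and multiply by $\eta/t$. On $B$ we obtain
\begin{equation}\label{eq:linear}
\varrho u=\frac1\kappa+\eta\,\Pi e'+\frac{\Pi\diag(QuQ)}{t\varrho}.
\end{equation}
Multiply by $\varrho\bar u$, average over $B$ and take real parts. By \eqref{eq:trace},
\[
\av{\varrho^2|u|^2}\le\frac{\av\varrho}\kappa+\av{\varrho\,\eta\Pi|e'|}+\av{|u|^2\varrho\Im r}-\frac1t\av{|u|^2\diag(J^2)}.
\]
The third term on the right is at most $\av{\varrho^2|u|^2}+\av{\varrho\,\Pi|e|}$. So the left-hand side cancels, and \eqref{eq:error} gives
\begin{equation}\label{eq:J2}
\frac1t\av{|u|^2\diag(J^2)}=\Os(\kappa^{-1}).
\end{equation}

\emph{Step 2.} To pass from $J^2$ to $J$ we use \eqref{eq:JM}. Let $\widetilde Z=\Re Z+\ii M\Gamma$ and $\widetilde R=(H_0-\widetilde Z)^{-1}$. Then $(h-\ii M)^{-1}=\Gamma^{1/2}\widetilde R\Gamma^{1/2}$, so that
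\begin{equation}\label{eq:JJ}
\varrho_x\Im R_{xx}\le\frac{2M^2}t(J^2)_{xx}+\frac2M\varrho_x\Im\widetilde R_{xx},\qquad x\in B.
\end{equation}
Take $M=\kappa^{1/3}$. The matrix $\widetilde Z$ is deterministic outside $B$ and constant on blocks. On $B$ it satisfies $\Im\widetilde Z\ge\eta$ and
\[
\log(2+|\widetilde Z-z|/\eta)\le C\log\kappa+|\mu|.
\]
As $n\eta\ge\kappa^3$, Lemma \ref{lem:uniformwegner} applied to $H_0$ gives $\langle\Im\diag\widetilde R\rangle=\Os(1)$. Multiply \eqref{eq:JJ} by $|u_x|^2/(1+\varrho_x)$ and average. By \eqref{eq:J2},
\begin{equation}\label{eq:Theta}
\Theta:=\av{|u|^2\frac{\varrho}{1+\varrho}\Im r}=\Os(\kappa^{-1/3}).
\end{equation}

\emph{Step 3.} For $x\in B$ we have
\begin{equation}\label{eq:Rprime}
\eta|R_{xx}'|\le\sum_y|R_{xy}|^2\Gamma_y|u_y|=\frac1{t\varrho_x}\sum_y|Q_{xy}|^2|u_y|.
\end{equation}
Let $a=\kappa^{-1/12}$. On the blocks where $\varrho<a$ we bound the middle expression by $\Im R_{xx}$. These blocks contribute at most $a+\av{|e|}$ to $\av{\eta|\diag R'|}$. On the other blocks we use the last expression and $\sum_x|Q_{xy}|^2=J_{yy}$. Their contribution is at most
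\[
\frac1a\av{|u|\varrho\Im r}\le\frac{\Theta^{1/2}}a\av{\varrho(1+\varrho)(\varrho+\Pi|e|)}^{1/2}=\Os(\kappa^{-1/12}),
\]
by \eqref{eq:Theta} and \eqref{eq:error}. Hence $\av{\eta|\diag R'|}=\Os(\kappa^{-1/12})$. By Lemma \ref{lem:loop} the same bound holds with $G$ in place of $R$.
\end{proof}

\section{Proof of Theorem \ref{th:deloc}}\label{sec:deloc}

In this section $G(z)=(H-z)^{-1}$.

\subsection{The averaged statement}

\begin{proof}[Proof of the second part of Theorem \ref{th:deloc}]
We may assume that $4\le M\le N$. Put $K=\sqrt M/2$ and $\eta=K/N$, and let
\[
\Delta_x(E)=|G_{xx}(E+\ii\eta)-G_{xx}(E+\ii/K)|.
\]
Integration of \eqref{eq:flat} gives $N^{-1}\sum_x\EE\Delta_x(E)\le CK^{-c}$.

Fix $x$. Let $\mathcal J$ be the set of $j$ with $\lambda_j\in I$ and $|\psi_j(x)|^2>M/N$, and let $U$ be the union of the intervals $[\lambda_j-\eta,\lambda_j+\eta]$ with $j\in\mathcal J$. For $E\in U$ we have $\Im G_{xx}(E+\ii\eta)\ge M/(2N\eta)=2K$, whereas $|G_{xx}(E+\ii/K)|\le K$. Therefore
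\[
\frac\pi2\sum_{j\in\mathcal J}|\psi_j(x)|^2\le\int_U\Im G_{xx}(E+\ii\eta)\,\dd E\le2\int_{I+[-1,1]}\Delta_x(E)\,\dd E .
\]
Averaging over $x$ and taking expectations gives the statement.
\end{proof}

\subsection{A local law for a single block}

For the pointwise bound we need to know that no block has a small density of states. This is the reason for allowing $B\ne\Lambda$ in Proposition \ref{prop:flat}.

\begin{lemma}\label{lem:block}
Let $z=E+\ii\eta$ with $\eta$ sufficiently small, and let $B\subset\Lambda$ be a box of scale $\ell=\lfloor\eta^{-\nu/d}\rfloor$. Then
\[
\frac1{|B|}\sum_{x\in B}G_{xx}(z)-m(z)=\Os(\eta^c).
\]
\end{lemma}
\begin{proof}
Let $\zeta=E+\ii\eta^a$, where $0<a<1$ will be small. Apply Proposition \ref{prop:flat} with $z_0=z$, and integrate from $z$ to $\zeta$. Since $|B|\eta\ge c\eta^{1-\nu}$, the Schur complement formula gives
\begin{equation}\label{eq:schur}
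\frac1{|B|}\sum_{x\in B}G_{xx}(z)=\frac1{|B|}\Tr(H_B-\zeta-\Sigma)^{-1}+\Os(\eta^{ca}),\qquad\Sigma=TG^\circ T^{\mathsf T}.
\end{equation}
Here $T=P_BHP_{\Lambda\setminus B}$ and $G^\circ=(H_{\Lambda\setminus B}-z)^{-1}$. We show that $\Sigma$ can be dropped.

Let $B'$ be the set of sites at distance more than $\ell^{1-\theta/4}$ from $\Z^d\setminus B$, and let $\Sigma'=P_{B'}\Sigma P_{B'}$. Both $\Sigma$ and $\Sigma'$ have nonnegative imaginary part, and their difference has rank at most $C|B|\ell^{-\theta/4}$. Hence
\begin{equation}\label{eq:drop}
\Big|\frac1{|B|}\Tr(H_B-\zeta-\Sigma)^{-1}-m_B(\zeta)\Big|\le C\eta^{-a}\ell^{-\theta/4}+\eta^{-2a}|B|^{-1/2}\|\Sigma'\|_2 .
\end{equation}
As $A$ has finite range, $P_{B'}T$ has independent centered Gaussian entries, and it is independent of $G^\circ$. Put
\[
\tau=\sum_{|x|>\ell^{1-\theta/4}}S(x),\qquad w_v=\frac1\tau\sum_{x\in B'}S(x-v),\quad v\in\Lambda\setminus B.
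\]
Then $0\le w_v\le1$ and $\sum_vw_v\le|B|$. Moreover,
\[
\tau^2/\eta\le C\eta^{(1+\theta)(1-\theta/4)-1}\le C\eta^{\theta/2}.
\]
Wick's formula, the Cauchy--Schwarz inequality and \eqref{eq:ward} give
\[
\EE\big[\|\Sigma'\|_2^2\,\big|\,G^\circ\big]\le\sum_{x\in B'}\Big|\sum_vS(x-v)G^\circ_{vv}\Big|^2+2\tau^2\sum_{v,v'}w_vw_{v'}|G^\circ_{vv'}|^2\le\frac{3\tau^2}\eta\sum_vw_v\Im G^\circ_{vv}.
\]
The last sum is $\Os(|B|)$ by Proposition \ref{prop:wegner}. Given $G^\circ$, the quantity $\|\Sigma'\|_2^2$ is a polynomial of degree four in Gaussian variables, so all its moments are comparable by hypercontractivity. Thus $\|\Sigma'\|_2^2=\Os(|B|\eta^{\theta/2})$.

Finally, $m_B(\zeta)-m(z)=\Os(\eta^{-2a}|B|^{-c_2}+\eta^{ca})$ by \eqref{eq:global} and the H\"older continuity of $m$. Combining this with \eqref{eq:schur} and \eqref{eq:drop}, and choosing $a$ small, we obtain the statement.
\end{proof}

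\subsection{The pointwise estimate}

\begin{lemma}\label{lem:pointwise}
Let $\rho>0$ on the compact interval $I$, and let $0<\eps<1/2$. There is $c>0$ such that, with overwhelming probability,
\begin{equation}\label{eq:pointwise}
\eta|G_{xx}'(E+\ii\eta)|\le N^{-c}\Im G_{xx}(E+\ii\eta)
\end{equation}
for all $x\in\Lambda$, $E\in I$ and $N^{-1+\eps}\le\eta\le N^{-\eps}$.
\end{lemma}
\begin{proof}
The ratio $\eta|G'_{xx}|/\Im G_{xx}$ is Lipschitz in $z$ with constant $C/\eta$. So it suffices to treat one point $z=E+\ii\eta$, with bounds uniform in $z$. We use the notation of Section \ref{sec:flat}, with $B=\Lambda$ and $\ell_B=L$. Now $\kappa$ is at least a fixed positive power of $N$. Also, a maximum over the sites costs only a factor $N^{1/p}$ in the $L^p$ norm, where $p$ can be taken arbitrarily large.

\emph{Step 1: reduction to $u$.} Let $\delta_*=(\EE_W\max_y\delta_y^2)^{1/2}$. By \eqref{eq:ex} we have $|e_x|^2\le\delta_*^2\Im R_{xx}(\Im R_{xx}+|e_x|)$, and so
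\[
|e_x|\le(\delta_*+\delta_*^2)\Im R_{xx}.
\]
By \eqref{eq:grad2}, $\log\Im G_{xx}$ is a Lipschitz function of the Gaussian vector, with constant at most one. Hence $\EE_W(\Im G_{xx})^p\le C_p(\EE_W\Im G_{xx})^p$, and a second use of \eqref{eq:grad2} gives
\[
\frac{G_{xx}-\EE_WG_{xx}}{\EE_W\Im G_{xx}}=\Os(1/\kappa).
\]
These bounds also hold on the circle of radius $\eta/2$ around $z$. On this circle the positive harmonic functions $\Im R_{xx}$ and $\EE_W\Im G_{xx}$ are at most three times their values at $z$. By Cauchy's formula, \eqref{eq:delta} and Markov's inequality, we have with overwhelming probability, for all $x$,
\begin{equation}\label{eq:relative}
|e_x|+\eta|e_x'|\le\kappa^{-1}\Im R_{xx},\qquad|G_{xx}-R_{xx}|+\eta|G_{xx}'-R_{xx}'|\le\kappa^{-1/2}\Im R_{xx}.
\end{equation}
By \eqref{eq:Rprime} we have $\eta|R'_{xx}|\le\|u\|_\infty\Im R_{xx}$. It therefore remains to prove that, with overwhelming probability,
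\begin{equation}\label{eq:goal}
\|u\|_\infty\le C\kappa^{-1}\log N .
\end{equation}

\emph{Step 2: a gap on every block.} With overwhelming probability $\max_x|\mu_x-m(z)|\le N^{-c}$. This follows from Theorem \ref{th:local} if $\ell=L$, and from Lemma \ref{lem:block} otherwise. Together with \eqref{eq:relative} it gives
\begin{equation}\label{eq:bulk}
|\mu|\le C,\qquad c\le\varrho\le C,\qquad|\Im r-\varrho|\le C/\kappa
\end{equation}
on all of $\Lambda$. We use \eqref{eq:JJ} again, this time with a large constant $M$. By \eqref{eq:bulk}, $\Im\widetilde Z\ge cMt$ and $|\widetilde Z-E-\ii Mt|\le CMt$. So \eqref{eq:harnack} and \eqref{eq:wegner} give, with overwhelming probability,
\[
\Pi\Im\diag\widetilde R\le C\,\Pi\Im\diag(H_0-E-\ii Mt)^{-1}\le C',
\]
with $C'$ independent of $M$. Average \eqref{eq:JJ} over a block and take $M$ large enough to absorb the last term. With $j=\Pi\diag J=t\varrho\Im r\asymp t$, we obtain
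\begin{equation}\label{eq:gap}
\Pi\diag(J^2)\ge c_3\,j,\qquad c_3=\frac1{4M^2}.
\end{equation}

\emph{Step 3: inverting the linear equation.} For functions $f$ that are constant on blocks, define
\[
\mathcal Kf=\frac{\Pi\diag(QfQ)}j,\qquad\|f\|_j^2=\sum_xj_x|f_x|^2=\Tr(|f|^2J).
\]
The operator $\mathcal K$ is a contraction in the maximum norm, because $\sum_y|Q_{xy}|^2=J_{xx}$. It is also a contraction for $\|\cdot\|_j$, because $|\Tr(\bar f_1Qf_2Q)|\le\|f_1\|_j\|f_2\|_j$. By \eqref{eq:trace} and \eqref{eq:gap}, $\Re\Tr(\bar fQfQ)\le(1-c_3)\|f\|_j^2$. Consequently $\mathcal L=(1+\mathcal K)/2$ satisfies
\[
\|\mathcal Lf\|_\infty\le\|f\|_\infty,\qquad\|\mathcal Lf\|_j^2\le(1-c_3/2)\|f\|_j^2 .
\]
We combine the two norms as in \cite{EKYY}. By \eqref{eq:linear}, \eqref{eq:relative}, \eqref{eq:bulk} and $|u|\le1$, we have $\|u-\mathcal Ku\|_\infty\le C/\kappa$. For every $k$,
\[
u=\mathcal L^ku+\frac12\sum_{i=0}^{k-1}\mathcal L^i(u-\mathcal Ku),
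\]
and hence $\|u\|_\infty\le C\sqrt N(1-c_3/2)^{k/2}+Ck/\kappa$. Taking for $k$ a large multiple of $\log N$ proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{th:deloc}]
On the event \eqref{eq:pointwise}, the function $\log\Im G_{xx}(E+\ii\eta)$ changes by at most $N^{-c}\log N$ between $\eta=N^{-\eps}$ and $\eta=N^{-1+\eps}$. At $\eta=N^{-\eps}$ we have $\Im G_{xx}\le N^\eps$. Therefore, for $\lambda_j\in I$ and large $N$,
\[
|\psi_j(x)|^2\le N^{-1+\eps}\Im G_{xx}(\lambda_j+\ii N^{-1+\eps})\le2N^{-1+2\eps}.
\]
Since $\eps$ is arbitrary, this proves the statement.
\end{proof}

\end{document}
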